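\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\un}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sm}{\mathsf m}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Geometric thresholds for fractional Schr\"odinger equations]{Sharp geometric thresholds for the exact controllability of fractional Schr\"odinger equations from measurable sets in any dimension}
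\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exact controllability of the equation $(\partial_t+i(-\Delta)^s)f=\un_\omega u$ on $\R^d$ from arbitrary measurable sets $\omega$. When $s>1$, we prove in any dimension that it holds if and only if $\omega$ is thick, and then in any positive time. More generally, we attach to every thick set which is not of full measure an exponent $s(\omega)\in[\frac12,1]$, computed from its density in thin tubes. Exact controllability holds in any time when $s>s(\omega)$ and in no time when $s<s(\omega)$. In particular, the geometric control condition is sufficient for all $s>\frac12$, with no regularity assumption and no enlargement of the control set. These results follow from a localization principle in frequency, without loss, for observability inequalities. The endpoint $s=s(\omega)$ is left open.
\end{abstract}

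\maketitle

\section{Introduction}

This article is concerned with the description of the measurable sets $\omega\subset\R^d$ from which one can control the fractional Schr\"odinger equation
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
(\partial_t+i(-\Delta)^s)f(t,x)=\un_\omega(x)u(t,x), & x\in\R^d,\ t>0,\\
f|_{t=0}=f_0\in L^2(\R^d),
\end{array}\right.
\end{equation}
with $s>0$, in the following sense:

\begin{definition}[Exact controllability]
The equation \eqref{eq} is exactly controllable from $\omega$ in time $T>0$ if, for all $f_0,f_T\in L^2(\R^d)$, some $u\in L^2((0,T)\times\R^d)$ drives the mild solution from $f_0$ to $f_T$ at time $T$.
\end{definition}

By duality, this property amounts to the observability inequality
\begin{equation}\label{obs}
\exists C>0,\ \forall f\in L^2(\R^d),\quad \|f\|_{L^2(\R^d)}^2\le C\int_0^T\|e^{it(-\Delta)^s}f\|^2_{L^2(\omega)}dt .
\end{equation}
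Miller's criterion turns it into an uncertainty principle for spherical shells:

\begin{proposition}[Miller {\cite[Corollary~2.17]{Mi}}]\label{miller}
The inequality \eqref{obs} holds for some $T>0$ if and only if there are $b,K>0$ such that, for all $\lambda\in\R$,
\begin{equation}\label{spec}
\supp\widehat f\subset\{\xi:\ ||\xi|^{2s}-\lambda|\le b\}\implies \|f\|_{L^2(\R^d)}\le K\|f\|_{L^2(\omega)} .
\end{equation}
\end{proposition}

We call $\supp\widehat f$ the spectrum of $f$. A set $\omega$ is $\gamma$-thick at scale $L$ if it fills a proportion at least $\gamma$ of every translate of $[0,L]^d$, and thick if this holds for some $\gamma,L>0$. Bounded spectra are well understood:

\begin{theorem}[Logvinenko--Sereda, Kovrijkine \cite{HJ,Ko}]\label{LS}
If $\omega$ is $\gamma$-thick at scale $L$ and the spectrum of $f$ lies in a cube of side $b$, then $\|f\|_{L^2(\R^d)}\le C(d,\gamma,Lb)\|f\|_{L^2(\omega)}$. Conversely, if such an inequality holds for all $f$ with spectrum in a given cube, then $\omega$ is thick.
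\end{theorem}

Martin and Pravda-Starov \cite{MPS} showed that thickness is necessary for the exact controllability of \eqref{eq}, and that it is sufficient when $d=1$ and $s\ge\frac12$; see also \cite{HWW,SSY} for $s=1$. When $d\ge2$, their sufficient condition comes from the work of Green, Jaye and Mitkovski \cite{GJM}. It requires the geometric control condition
\begin{equation}\label{GCC}
\exists\gamma,L>0,\quad \omega\text{ fills a proportion at least $\gamma$ of every line segment of length }L,
\end{equation}
and it gives controllability only from the neighborhoods $\{\dist(\cdot,\omega)<\delta\}$.

Later results in dimension $d\geq2$ assume some regularity or some structure. Green and Kleinhenz \cite{GK} proved that, for uniformly continuous observation functions and $\frac12\le s<1$, observability is equivalent to geometric control. They noticed that, for rough sets, a weaker density condition in thin tubes is necessary. For $s=1$, observability is known from periodic open sets \cite{Ta}, from periodic measurable sets in the plane \cite{LBM}, under a comb condition for uniformly continuous functions \cite{GK}, from sets which are dense at scales tending to zero at infinity \cite{LBY}, and from radial thick sets \cite{WX}. For bounded measurable weights on the two-dimensional torus, Jaye and Sethi \cite{JS} obtained an uncertainty principle under geometric control for shells of radius $R$ and width $R^{-1/2}$.

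In this work, the dimension is arbitrary and $\omega$ is only measurable. We show that thickness characterizes exact controllability when $s>1$ (Corollary~\ref{cor1}), and that \eqref{GCC} gives exact controllability from $\omega$ itself when $s>\frac12$ (Corollary~\ref{cor2}). Both are cases of Theorem~\ref{main}, which decides the question, for each measurable set, for all values of $s$ but one. The remaining value is not settled here. It includes the conjecture that every thick set controls the case $s=1$ (see \cite[Section~1]{WX}), and the question of whether \eqref{GCC} suffices when $s=\frac12$ (see \cite[Section~1]{JS}). Our constants are obtained by contradiction and are not explicit.

The main tool is Theorem~\ref{loc}, which says that it is enough to test an observability inequality on solutions with small spectrum. Its proof has two parts: the densities $|e^{it\Delta}f|^2$ cannot concentrate at small scales, and they cannot vanish at small scales. On tori, an implication from the first property to the second was established by Burq and Zhu \cite{BZ}.

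For the first part, we treat separately the frequencies which are near a finite family of hyperplanes, and use a Fourier overlap estimate for the others. The same division is made by Wan and Yang \cite{WY} in their recent proof of lossless subcritical decoupling. We need an estimate relative to local averages, and we prove it directly by an entropy argument. The principle that transverse flows prevent concentration is related to the work of De Philippis and Rindler \cite{DR}. For the second part, we use outer functions along the rays, in the tradition of \cite{HJ}, and an induction over affine subspaces of the frequency space.

\section{Statements of the main results}

\subsection{Exact controllability of fractional Schr\"odinger equations}

An $(r,R)$-tube is a rectangular box, of any position and orientation, with $d-1$ sides of length $r$ and one side of length $R$.

\begin{definition}
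For a measurable set $\omega\subset\R^d$, let $\beta(\omega)\in[0,+\infty]$ be the infimum of the numbers $\beta>0$ such that
\begin{equation}\label{tube}
\liminf_{r\to0}\ \inf\Big\{\frac{|\omega\cap P|}{|P|}:\ P\text{ is an }(r,r^{-\beta})\text{-tube}\Big\}>0 .
\end{equation}
The critical exponent of $\omega$ is $s(\omega)=\frac{1+\beta(\omega)}{2+\beta(\omega)}\in[\frac12,1]$, with $s(\omega)=1$ if $\beta(\omega)=+\infty$.
\end{definition}

By cutting tubes lengthwise, one sees that \eqref{tube} holds for all $\beta>\beta(\omega)$.

\begin{theorem}\label{main}
Let $d\ge1$, $s>0$ and let $\omega\subset\R^d$ be measurable.
\begin{itemize}
\item[$(i)$] If $\omega$ is thick and $s>s(\omega)$, then \eqref{eq} is exactly controllable from $\omega$ in any time $T>0$.
\item[$(ii)$] If $\omega$ is not thick, or if $s<s(\omega)$ and $|\R^d\setminus\omega|>0$, then \eqref{eq} is not exactly controllable from $\omega$ in any time.
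\end{itemize}
\end{theorem}

The new assertion is $(i)$; the necessary conditions in $(ii)$ are essentially those of \cite{MPS,GK}. Since $s(\omega)\le1$, we obtain a complete characterization above the Laplacian:

\begin{corollary}\label{cor1}
Let $d\ge1$ and $s>1$. The equation \eqref{eq} is exactly controllable from a measurable set $\omega$ in some time if and only if $\omega$ is thick. It is then exactly controllable in any time.
\end{corollary}

Condition \eqref{tube} implies thickness, and \eqref{GCC} implies $\beta(\omega)=0$ by Fubini's theorem. Hence:

\begin{corollary}\label{cor2}
If a measurable set $\omega\subset\R^d$ satisfies \eqref{GCC} and $s>\frac12$, then \eqref{eq} is exactly controllable from $\omega$ in any time. For the free Schr\"odinger equation $s=1$, the same holds as soon as \eqref{tube} is satisfied for some $\beta$.
\end{corollary}

All intermediate exponents occur, as shown by this variant of an example of \cite{GK}:

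\begin{example}
Let $d\ge2$ and $0<\beta<+\infty$. The complement $\omega$ of the horn $\{(x',x_d):\ x_d\ge1,\ |x'|\le x_d^{-1/\beta}\}$ satisfies $\beta(\omega)=\beta$.
\end{example}

\begin{proof}
The horn contains $(r,cr^{-\beta})$-tubes for small $r$. On the other hand, it is covered by a cylinder of radius $\eps r$ and a set of diameter $C_\eps r^{-\beta}$. If $\beta'>\beta$, these fill less than half of any $(r,r^{-\beta'})$-tube, when first $\eps$ and then $r$ are small.
\end{proof}

\subsection{Localization of observability inequalities}

\begin{theorem}\label{loc}
For all $d\ge1$ and $\gamma,\delta>0$, there are $c,\ell_0>0$ with the following property. Let $\ell\ge\ell_0$ and $T\ge\ell^{2+\delta}$. Let $\Sigma$ be a closed subset of the closed unit ball, and let $E\subset[0,T]\times\R^d$ be measurable. Assume that
\[
\frac1T\int_E|e^{it\Delta}f|^2\,dt\,dx\ge\gamma\|f\|^2_{L^2(\R^d)}
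\]
whenever the spectrum of $f$ lies in the intersection of $\Sigma$ with a closed ball of radius $1/\ell$. Then the same inequality holds, with $c$ in place of $\gamma$, for all $f$ with spectrum in $\Sigma$.
\end{theorem}

The point is that $c$ does not depend on $\ell$ or on $E$. The proof is given in Section~\ref{sec5}. We deduce an uncertainty principle:

\begin{corollary}\label{shell}
Let $\gamma,\delta>0$ and $\ell\ge1$. If $\omega$ fills a proportion at least $\gamma$ of every $(\ell,\ell^2)$-tube, then
\[
\supp\widehat f\subset\{1-\ell^{-2-\delta}\le|\xi|\le1\}\implies\|f\|_{L^2(\R^d)}\le C(d,\gamma,\delta)\|f\|_{L^2(\omega)} .
\]
\end{corollary}

\begin{proof}
For bounded $\ell$, this is Theorem~\ref{LS}. Let $\Sigma$ be the shell, $T=\ell^{2+\delta/2}$ and $E=[0,T]\times\omega$. For $f$ with spectrum in $\Sigma$ and $0\le t\le T$, we have $\|e^{it\Delta}f-e^{-it}f\|_2\le2\ell^{-\delta/2}\|f\|_2$. Therefore
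\[
\frac1T\int_E|e^{it\Delta}f|^2=\|f\|_{L^2(\omega)}^2+O(\ell^{-\delta/2})\|f\|_2^2 .
\]
The intersection of $\Sigma$ with a ball of radius $1/\ell$ lies in a $(C/\ell,C/\ell^2)$-tube. After a linear change of variables, Theorem~\ref{LS} gives $\|f\|_{L^2(\omega)}\ge c(d,\gamma)\|f\|_2$ for such spectra. Thus Theorem~\ref{loc} applies when $\ell$ is large.
\end{proof}

After dilation, this gives constants independent of $R\geq1$ for shells of radius $R$ and width $R^{-1-\eps}$ when $\omega$ is thick, and of width $R^{-\eps}$ under \eqref{GCC}. The two open questions recalled in the introduction correspond to $\eps=0$.

\begin{proof}[Proof of Theorem~\ref{main}]
$(i)$ Let $b>0$ and $R=(\lambda+b)^{1/2s}$, with $\lambda$ large. The frequency set in \eqref{spec} lies in $\{1-C_{s,b}R^{-2s}\le|\xi|/R\le1\}$. If $s>1$, let $r$ be a large constant. If $s\le1$, pick $\sigma\in(s(\omega),s)$ and let $r=R^{\sigma-1}$, so that $Rr^2=r^{-\beta}$ with $\beta=\frac{2\sigma-1}{1-\sigma}>\beta(\omega)$. In both cases, $\omega$ fills a fixed proportion of all $(r,Rr^2)$-tubes, and $\ell=Rr$ satisfies $\ell^{2+\delta}=o(R^{2s})$ for some $\delta>0$. Corollary~\ref{shell}, applied to the set $R\omega$, gives \eqref{spec} for $\lambda\ge\lambda_0(b)$, with $K$ independent of $b$. We conclude by Proposition~\ref{anytime}.

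$(ii)$ Assume that \eqref{spec} holds for all $\lambda$. The case $\lambda=0$ shows that $\omega$ is thick. Let $s<1$. For $\lambda=R^{2s}$ large, the frequency set contains $(cR^{1-s},cR^{1-2s})$-tubes of all orientations. We test \eqref{spec} on the modulated affine images of a fixed Schwartz function with compact spectrum. It follows that $\omega$ fills a proportion $\gamma>0$ of all $(CR^{s-1},CR^{2s-1})$-tubes, with $C$ and $\gamma$ independent of $R$. If $s\ge\frac12$, this gives $\beta(\omega)\le\frac{2s-1}{1-s}$, that is, $s\ge s(\omega)$. If $s<\frac12$, all sides of these tubes tend to zero. Then $\omega$ fills a proportion $\gamma$ of every cube, and its complement is negligible by the Lebesgue density theorem.
\end{proof}

\subsection{Two results on periodic waves}\label{periodic}

From now on, $C$ and $c$ denote positive constants depending only on $d$, unless otherwise indicated, and $D=-i\nabla_x$. We fix a small constant $\kappa=\kappa(d)>0$; the constants in $O(\kappa)$ do not depend on $\kappa$.

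Let $L\ge2$, and let $\T=\R^d/L^3\Z^d$ carry its probability Haar measure $dx$. We define
\[
\zeta(t)=c_0\,\frac{1-e^{-1-i\kappa t/L^2}}{1+i\kappa t/L^2},\qquad d\mu=L^{-2}|\zeta(t)|^2dt\,dx,
\]
where $c_0>0$ makes $\mu$ a probability measure on $\R\times\T$. The function $\zeta$ has spectrum $[-\kappa L^{-2},0]$, and $|\zeta(t)|$ is comparable to $\langle t/L^2\rangle^{-1}$.

Let $\Lambda=(dL)^{-1}\Z^d\cap B(0,2)$. A \emph{wave} is a function $u=e^{it\Delta}\sum_{\theta\in\Lambda}f_\theta$, where $f_\theta$ is a trigonometric polynomial on $\T$ with spectrum in $B(\theta,1/L)$. We set
\[
\|u\|=\|u(0)\|_{L^2(\T)},\qquad\|u\|_*=\inf\Big(\sum_\theta\|f_\theta\|_\infty^2\Big)^{1/2},
\]
the infimum being over all such representations. Thus $\|u\|\le C\|u\|_*$. A space-time set is \emph{$(L,h)$-thin} if each of its time slices fills a proportion at most $e^{-h}$ of every translate of $[0,L]^d$.

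\begin{proposition}\label{P1}
For every $N$, there is $C_N$ independent of $L$ such that, for all $h\ge1$, all $(L,h)$-thin sets $E\subset\R\times\T$ and all waves $u$,
\[
\int_E|u|^2d\mu\le C_Nh^{-N}\big(\|u\|^2+e^{-h^{6/5}}\|u\|_*^2\big).
\]
\end{proposition}

It will be essential that $6/5>1$.

The second result concerns a sequence $L\to+\infty$. All objects depend on its index, which we omit. A \emph{family} $F=(F_i)$ consists of waves indexed by a measure space. We write $|F|^2=\int|F_i|^2di$, and we define $\|F\|^2$ and $\|F\|_*^2$ in the same way. The family is \emph{tame}, with modulus $A(\cdot)$, if for each $\eps>0$ there are families $F'$ with $\limsup\|F-F'\|\le\eps$ and $\limsup\|F'\|_*\le A(\eps)$.

Fix an even function $0\le\phi\in C_c^\infty(B(0,1))$ with $\|\phi\|_2=1$, and put $\phi_{r,\eta}(\xi)=r^{d/2}\phi(r(\xi-\eta))$. On $\R^d$ and on $\T$, we have
\begin{equation}\label{gabor}
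\int_{\R^d}|\phi_{r,\eta}(D)f|^2d\eta=\Gamma_r*|f|^2,\qquad\Gamma_r=r^{-d}\Gamma(\cdot/r),\quad\widehat\Gamma=\phi*\phi .
\end{equation}
Here $\Gamma$ is an even Schwartz probability density with $\Gamma(0)>0$. We let $\Gamma_0$ be the Dirac mass.

\begin{proposition}\label{P2}
Let $F$ be tame, $E\subset[0,L^2]\times\T$ be measurable and $r=o(L)$. If $\int_E|F|^2d\mu\to0$, then $\int_E\Gamma_r*|F|^2d\mu\to0$.
\end{proposition}

\section{Proof of Proposition~\ref{P1}}

We fix $L$ and write $\mu(g)=\int g\,d\mu$. Let $P_y=e^{-y|D|}$ be the Poisson semigroup in $x$, and $g_y=P_yg$. If a multiplier $m$, possibly with values in operators between Hilbert spaces, satisfies $|\partial^\alpha m|\le Ay^{|\alpha|}$ for $|\alpha|\le d+1$, then
\begin{equation}\label{local}
P_y|m(D)f|^2\le CA^2P_y|f|^2\quad\text{pointwise}.
\end{equation}
After scaling, this is the boundedness of multiplication by $m$ on $H^{-(d+1)/2}(\R^d)$.

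Let $\eps(h)$ be the best constant which can replace $C_Nh^{-N}$ in Proposition~\ref{P1}. Clearly $\eps(h)\le\min(1,CL^{3d}e^{-h})$. For any wave $v$ and $a\ge\|v\|_*^2$, we have
\begin{equation}\label{level}
\int_{\{|v|^2>e^{2h}a\}}|v|^2d\mu\le\big(\eps(h)+Ce^{-ch}\big)\big(\|v\|^2+e^{-h^{6/5}}a\big).
\end{equation}
Indeed, $\|e^{it\Delta}f_\theta\|_\infty\le C\langle t/L^2\rangle^C\|f_\theta\|_\infty$. By local orthogonality, the averages of $|v(t)|^2$ on cubes of side $L$ are at most $C\langle t/L^2\rangle^Ca$. The part of the level set where $\langle t/L^2\rangle\le ce^{ch}$ is therefore $(L,h)$-thin, and the other times have weight at most $Ce^{-ch}$.

The scale $y$ now ranges over $2^\Z L$. Choose finitely many smooth functions $\psi$, each supported in a ball $B(k_\psi,\kappa)$ with $\frac12\le|k_\psi|\le2$, such that $\sum_\psi\sum_y\psi(yk)=1$ for $k\ne0$. For a given $\psi$ and a bounded function $g\ge0$, define
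\[
K_y=\psi(yD),\qquad S_yg=\frac{K_yg}{g_y},\qquad\cQ(g)=\cQ_\psi(g)=\sum_{y\le L}\int\frac{|K_yg|^2}{g_y}\,d\mu,
\]
with $0/0=0$. Then $|S_yg|\le C$, and $\cQ$ is subadditive. In the rest of this section, sums are over $y\le L$. Lemma~\ref{entropy} in the appendix gives, for bounded $f,g\ge0$,
\begin{gather}
\sum_y\int\min(g_y,f_y)|S_yg-S_yf|^2d\mu\le C\mu(g)\log\Big(e+\frac{\mu(f)}{\mu(g)}\Big),\label{E1}\\
\cQ(g)\le C\int g\log\frac g{\mu(g)}\,d\mu,\label{E2}\\
(h-C)\mu(g)\le C\sum_\psi\cQ_\psi(g)\quad\text{if $g$ vanishes outside an $(L,h)$-thin set}.\label{E3}
\end{gather}
The function $\psi$ is fixed until the last step.

\subsection*{Step 1. Two waves with different velocities}

\begin{lemma}\label{pair}
Let $y_0\le L$, and let $v_1,v_2$ be waves with spectra in $B(\xi_1,\kappa/y_0)$ and $B(\xi_2,\kappa/y_0)$, where $|y_0(\xi_1-\xi_2)-k_\psi|\le3\kappa$. If $0\le g\le\min(|v_1|^2,|v_2|^2)$, then
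\[
\cQ(g)\le C\mu(g)\log\Big(e+\frac{\|v_1\|^2+\|v_2\|^2}{\mu(g)}\Big).
\]
\end{lemma}

\begin{proof}
Put $f_i=|\zeta v_i|^2$ and $G=|\zeta|^2g$, and integrate with respect to $L^{-2}dt\,dx$. By \eqref{E1}, it suffices to bound $\sum_y\int G_y|S_yf_1|^2$, in which only the scales $y\ge y_0$ contribute. We substitute $(y_0t,x+2y_0t\xi_2)$ for $(t,x)$. The space-time spectrum of $f_i$ then lies in
\[
\{(\tau,k):\ |\tau+2y_0k\cdot(\xi_i-\xi_2)|\le2\kappa|k|+\kappa/L\}.
\]
When $yk\in\supp\psi$, this means $y\tau=-2|k_\psi|^2+O(\kappa)$ for $i=1$, and $y\tau=O(\kappa)$ for $i=2$. If $\vartheta\in C_c^\infty(-10,-\frac18)$ equals $1$ on $[-9,-\frac14]$, we get
\begin{equation}\label{sep}
\vartheta(yD_t)K_yf_1=K_yf_1,\qquad\vartheta(yD_t)K_yf_2=0 .
\end{equation}

Consider the probability densities $p^y(t)=cy^{-1}\langle t/y\rangle^{-2d-6}$ and $q^y=p^y*p^{y/2}*\dots*p^{y_0}$, and let $q^{y_0/2}$ be the Dirac mass. Set $\widetilde f_y=q^y*_tP_yf$, so that $\widetilde f_y=(p^y\otimes P_{y/2})*\widetilde f_{y/2}$. The Fourier transform of $\langle t\rangle^{-2d-6}$ is $e^{-|\tau|}$ times a polynomial in $|\tau|$ with positive coefficients. Hence $1/\widehat{q^{y/2}}(\tau/y)$ is smooth on $\supp\vartheta$, uniformly in $y$. It follows that $\vartheta(yD_t)K_yf$ is the convolution of $\widetilde f_{y/2}$ with a kernel bounded by $Cp^y\otimes P_{y/2}$. We apply \eqref{chain2} to the pairs $(G,f_1)$ and $(G,f_2)$. By \eqref{sep} and the triangle inequality,
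\[
\sum_y\int\widetilde G_y|Z_y|^2\le C\mu(g)\log\Big(e+\frac{\|v_1\|^2+\|v_2\|^2}{\mu(g)}\Big),\qquad Z_y=\frac{K_yf_1}{\widetilde f_{1,y}} .
\]

It remains to remove the time averages. Applying \eqref{local} to the propagator, cut off to $|\xi-\xi_2|\le C/y_0$, we get $f_{1,y}(t+t',x)\le C\langle t'/y\rangle^{2d+4}f_{1,y}(t,x)$. Thus $\widetilde f_{1,y}\le Cf_{1,y}$, and $|S_yf_1|\le C|Z_y|$. Moreover $\widetilde f_{1,y}(t+t',x)\le C\langle t'/y\rangle^{2d+6}\widetilde f_{1,y}(t,x)$. The first identity in \eqref{sep} then gives $|Z_y|^2\le Cp^y*_t|Z_y|^2\le Cq^y*_t|Z_y|^2$. Therefore $\int G_y|S_yf_1|^2\le C\int\widetilde G_y|Z_y|^2$.
\end{proof}

\subsection*{Step 2. A family of hyperplanes}

Let $h$ be large and $n=h^{3/2}$. Let $u=e^{it\Delta}\sum f_\theta$ be a nonzero wave with
\begin{equation}\label{norm}
\|u\|\le1,\qquad\sum_\theta\|f_\theta\|_\infty^2\le e^n .
\end{equation}
Let $\nu$ be the probability measure on $\Lambda$ with weights proportional to $\|f_\theta\|_\infty^2$. We put
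\[
\rho=1+|u|^2,\qquad\cE=e^{-ch}+\sum_{j\in\Z,\ j\ge n}j\,\eps(j).
\]

There is a family $\cH$ of at most $e^{Cn}$ affine hyperplanes, whose normals make an angle $O(\kappa)$ with $k_\psi$, such that $\dd(\xi)=\dist(\xi,\bigcup\cH)$ satisfies
\begin{equation}\label{light}
\nu\{\xi:\ \dist(\xi,H)<\tfrac12\dd(\xi)\}\le e^{-5n}
\end{equation}
for every hyperplane $H$ orthogonal to a vector of $\supp\psi$. To see this, take $k_\psi$ vertical and write $H=\{\xi_d=a\cdot\xi'+b\}$, with $a=O(\kappa)$. We may assume $|b|\le10$, since truncating $b$ brings $H$ closer to $\Lambda$. Enclose these parameters $(a,b)$ in a simplex on which $a=O(\kappa)$. Each $\xi$ defines the affine function $l_\xi(a,b)=\xi_d-a\cdot\xi'-b$. Apply Lemma~\ref{cutting} to the hyperplanes $\{l_\xi=0\}$, weighted by $\nu$, with $\delta=e^{-5n}$. Let $\cH$ be given by the vertices of the resulting simplices. If $l_\xi$ does not change sign on the simplex containing $(a,b)$, then $|l_\xi(a,b)|$ is at least the minimum of $|l_\xi|$ over its vertices. This proves \eqref{light}.

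Take a smooth Whitney partition of unity $(\varphi_W)$ on $\{\dd>0\}$, subordinate to balls $W=B(\xi_W,r_W)$ with $r_W=\kappa\,\dd(\xi_W)$, the balls $3W$ having bounded overlap. Let $\widetilde\varphi_W$ be an adapted bump function equal to $1$ on $\frac32W$ and supported in $2W$. Set
\[
\mathcal W_y=\{W:\ r_W\ge10/y\},\qquad\lambda_y=1-\sum_{W\in\mathcal W_y}\varphi_W,\qquad F_W=\widetilde\varphi_W(D)u\ \overline{\varphi_W(D)u}.
\]
Then $\lambda_y$ is supported in $\{\dd\le C/y\}$, and
\begin{equation}\label{split}
K_y\rho=\sum_{W\in\mathcal W_y}K_yF_W+K_y\big(u\,\overline{\lambda_y(D)u}\big).
\end{equation}

\subsection*{Step 3. Frequencies far from the hyperplanes}

We claim that
\begin{equation}\label{far}
\sum_y\int\Big|\sum_{W\in\mathcal W_y}K_yF_W\Big|^2\frac{d\mu}{\rho_y}\le C\cE .
\end{equation}
For $W\in\mathcal W_L$, let $\nu_W=\nu(3W)$ and $\rho_W=|\widetilde\varphi_W(D)u|^2+|\varphi_W(D)u|^2$. Both waves in $\rho_W$ satisfy $\|\cdot\|_*^2\le Ce^n\nu_W$, so we may assume $\nu_W>0$. Write $F_W=F_W^\flat+F_W^\sharp$, where $F_W^\sharp$ is the restriction of $F_W$ to $\{\rho_W>e^{4n}\nu_W\}$.

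Let $A_{W,y}$ be the space-time multiplier $\vartheta_0(y(\tau+2k\cdot\xi_W)/r_W)$, where $\vartheta_0\in C_c^\infty(-10,10)$ equals $1$ on $[-9,9]$. It fixes $K_yF_W$. It is a convolution in the direction $(1,2\xi_W)$ with a Schwartz kernel at the time scale $y/r_W\le L^2$. The convolution $A^+_{W,y}$ with the modulus of this kernel is thus bounded on $L^1(\mu)$ and $L^2(\mu)$.

If $(\tau,k)$ is in the spectrum of $\zeta A_{W,y}K_yF_W^\flat$, then $3W$ lies within distance $15r_W$ of the hyperplane $\{\xi:\ \tau+2k\cdot\xi=0\}$. For fixed $(\tau,k)$, the sum of the corresponding $\nu_W$ is at most $Ce^{-5n}$, by \eqref{light}. Plancherel's theorem and the Cauchy--Schwarz inequality give
\[
\sum_y\int\Big|\sum_{W\in\mathcal W_y}A_{W,y}K_yF_W^\flat\Big|^2d\mu\le Ce^{-5n}\sum_W\frac{\mu(|F_W^\flat|^2)}{\nu_W}\le Ce^{-n}\sum_W\mu(\rho_W)\le Ce^{-n}.
\]
Since $\rho_y\ge1$, this settles the contribution of the $F_W^\flat$.

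The function $F_W^\sharp$ is a combination, with coefficients $\pm1,\pm i$, of four functions $b_W$ such that $0\le b_W\le\rho_W\un_{\{\rho_W>e^{4n}\nu_W\}}$. Applying \eqref{local}, first to the multipliers $e^{-it|\xi-\xi_W|^2}$ cut off to $3W$ and then to the vector $(\varphi_W,\widetilde\varphi_W)_{W\in\mathcal W_y}$, we get
\[
\sum_{W\in\mathcal W_y}A^+_{W,y}P_y\rho_W\le C\sum_{W\in\mathcal W_y}P_y\rho_W\le C\rho_y .
\]
Hence, by the Cauchy--Schwarz inequality,
\[
\Big|\sum_{W\in\mathcal W_y}A_{W,y}K_yb_W\Big|^2\le C\rho_y\sum_{W\in\mathcal W_y}A_{W,y}^+\Big(\frac{|K_yb_W|^2}{P_yb_W}\Big).
\]
The contribution to \eqref{far} is thus at most $C\sum_W\cQ(b_W)$. By \eqref{E2} and the inequality $\log z\le n+e^{-n}z$,
\[
\cQ(b_W)\le C\int b_W\Big(n+\log\frac{b_W}{\nu_W}\Big)d\mu+Ce^{-n}\nu_W .
\]
For each integer $j\ge n$, the estimate \eqref{level} gives
\[
\sum_W\int_{\{\rho_W>Ce^{2j+n}\nu_W\}}\rho_W\,d\mu\le C(\eps(j)+e^{-cj}).
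\]
Summing over these levels, we obtain $\sum_W\cQ(b_W)\le C\cE$, which proves \eqref{far}.

\subsection*{Step 4. Frequencies near the hyperplanes}

At each scale $y$, we decompose $u$ and $\lambda_y(D)u$ by a smooth partition of unity subordinate to boundedly overlapping balls of radius $\kappa/y$. The last term in \eqref{split} becomes $\sum_eK_y(v_e\overline{v_e'})$. Here $e$ runs over pairs of balls which lie in $\{\dd\le C/y\}$ and are positioned as in Lemma~\ref{pair}, with $y_0=y$. We write $y_e=y$. Each ball belongs to $O(1)$ pairs, and there are finitely many nonzero terms in all. With $\sigma_e=\min(|v_e|^2,|v_e'|^2)$, the Cauchy--Schwarz inequality and \eqref{local} give
\begin{equation}\label{near}
\big|K_y\big(u\,\overline{\lambda_y(D)u}\big)\big|^2\le C\rho_y\sum_{y_e=y}P_y\sigma_e .
\end{equation}
Let $\sm(I)=\|\un_I(D)u\|^2$.

\begin{lemma}\label{sort}
Let $a\in\{1,2\}$ and $0<\alpha\le1$. Consider a collection of such pairs $e=\{I_e,J_e\}$, with $\sm(2aI_e)\le\alpha\,\sm(2aJ_e)$. After removing a subcollection on which $\sum\sm(I_e)\le e^{-n}$, the balls $aI_e$ overlap at most $C+Cn/\log(e/\alpha)$ times.
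\end{lemma}

\begin{proof}
If $5I_e$ meets no hyperplane of $\cH$, then $\dd$ is comparable to $1/y_e$ on $2I_e$. These balls have bounded overlap, and we set them aside. For the other pairs, write $e\prec e'$ if $5I_e\cup4J_e\subset2aI_{e'}$. The height of $e$ is the largest $k$ for which there is a chain $e\prec e_1\prec\dots\prec e_k$.

Fix $H\in\cH$, and consider the pairs such that $5I_e$ meets $H$. If $e$ is such a pair and $e\prec e'$, then so is $e'$. For these pairs, $4J_e$ is at distance comparable to $1/y_e$ from $H$, so the balls $4J_e$ have bounded overlap. Let $T_k$ be the sum of $\sm(2aI_e)$ over those of height at least $k$. Then $T_0\le C$. Each pair of height greater than $k$ lies below a pair of height exactly $k$, so that
\[
T_{k+1}\le\sum_{e'\text{ of height }k}\ \sum_{e\prec e'}\alpha\,\sm(2aJ_e)\le C\alpha(T_k-T_{k+1}).
\]
Hence $T_k\le C(\alpha/e)^{ck}$. Since $\#\cH\le e^{Cn}$, we may remove all pairs of height larger than $C+Cn/\log(e/\alpha)$. Finally, if $aI_e$ meets $aI_{e'}$ and $y_e\ge Cy_{e'}$, then $e\prec e'$. The bound on the heights therefore bounds the overlap.
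\end{proof}

We apply the lemma twice. We first take $a=1$ and $\alpha=e^{-h^{3/4}}$, for the pairs whose balls can be labelled so that $\sm(2I_e)\le\alpha\,\sm(2J_e)$. For the other pairs, we take $a=2$ and $\alpha=1$, with the labelling $\sm(4I_e)\le\sm(4J_e)$. The removed pairs satisfy $\sum\mu(\sigma_e)\le2e^{-n}$. Let $\cP_1$ and $\cP_2$ be the two remaining collections. By \eqref{local} and the overlap bounds,
\begin{gather}
\sum_{e\in\cP_1,\ y_e\le y}P_y\sigma_e\le Ch^{3/4}\rho_y,\qquad\sum_{e\in\cP_2,\ y_e\le y}P_y\sigma_e\le Cn\rho_y,\label{carl}\\
\sum_{e\in\cP_2}\big(\|v_e\|^2+\|v_e'\|^2\big)\le2e^{h^{3/4}}\sum_{e\in\cP_2}\sm(2I_e)\le Cne^{h^{3/4}}.\label{bal}
\end{gather}

\subsection*{Step 5. A tail estimate}

Set
\[
Q_y=\sum_{y\le y'\le L}P_{y'}|S_{y'}\rho|^2,\qquad Q=\sup_yQ_y,\qquad\Phi(a)=\int_{\{Q>a\}}\rho\,d\mu .
\]
We prove that, for $a\ge h$,
\begin{equation}\label{tail}
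\int_a^{+\infty}\Phi\le Ch^{3/4}\Phi(a)\log\frac C{\Phi(a)}+C\cE .
\end{equation}
Since $|S_y\rho|\le C$, we have
\begin{equation}\label{loglip}
|Q_y(t,x)-Q_y(t,x')|\le C\log(2+|x-x'|/y).
\end{equation}
The left-hand side of \eqref{tail} is
\[
\int\rho\,(Q-a)_+d\mu\le\sum_y\int P_y(\rho\un_{\{Q_y>a\}})|S_y\rho|^2d\mu .
\]
In this sum, the regions $\{Q_y\le a/2\}$ contribute at most $Ce^{-ca}$. Indeed, fix $(t,x')$, and let $y_*$ be the largest scale with $Q_{y_*}(t,x')>a$. If $y\le y_*$ and $Q_y(t,x)\le a/2$, then $|x-x'|\ge e^{ca}y_*$, by \eqref{loglip} at the scale $y_*$. The kernel of $P_y$ gives mass at most $Ce^{-ca}y/y_*$ to these points $x$, and this is summable over $y\le y_*$.

Let $R_y=P_y(\rho\un_{\{Q>a\}})/\rho_y\le1$. By \eqref{split}, \eqref{far} and \eqref{near},
\begin{equation}\label{two}
\int_a^{+\infty}\Phi\le C\cE+C\sum_{e\in\cP_1}\int R_{y_e}P_{y_e}\sigma_e\,d\mu+C\sum_{e\in\cP_2}\int_{\{Q_{y_e}>a/2\}}P_{y_e}\sigma_e\,d\mu .
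\end{equation}

The first sum is estimated by a Carleson embedding argument. Choose $(t,X_0)$ with law $\rho\,d\mu/\mu(\rho)$, and let $X_y-X_0$ be an independent Cauchy process, with semigroup $P_y$. Let $\mathcal F_y$ be generated by $t$ and the $X_{y'}$ with $y'\ge y$. For $y'\le y$, the conditional expectation of $(f/\rho_{y'})(t,X_{y'})$ given $\mathcal F_y$ is $(P_{y-y'}f/\rho_y)(t,X_y)$. We evaluate $R_y$ and $a_y=\sum_{e\in\cP_1,y_e=y}P_y\sigma_e/\rho_y$ at $(t,X_y)$. As $y$ decreases, $R_y$ is a martingale with values in $[0,1]$ and mean at most $\Phi(a)$. By \eqref{carl}, $\mathbb E(\sum_{y'\le y}a_{y'}|\mathcal F_y)\le Ch^{3/4}$. Put $R_y^*=\max_{y\le y'\le L}R_{y'}$ and $R^*_{2L}=0$. Then
\[
\mathbb E\sum_yR_ya_y\le\mathbb E\sum_y(R_y^*-R_{2y}^*)\sum_{y'\le y}a_{y'}\le Ch^{3/4}\,\mathbb E\sup_yR_y\le Ch^{3/4}\Phi(a)\log\frac C{\Phi(a)},
\]
by Doob's weak-type inequality.

For the second sum, let $g_e=\sigma_e\un_{\{Q_{y_e}>a/4\}}$ and $g=\sum_{e\in\cP_2}g_e$. By \eqref{loglip} and \eqref{carl}, this sum is at most $\mu(g)+Cne^{-ca}$. By \eqref{carl} and \eqref{E1},
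\[
\frac a4\mu(g)\le\sum_e\mu(g_eQ_{y_e})\le\sum_y\int\min(g_y,Cn\rho_y)|S_y\rho|^2d\mu\le2\cQ(g)+C\mu(g)\log\Big(e+\frac{Cn}{\mu(g)}\Big).
\]
On the other hand, Lemma~\ref{pair}, the concavity of the logarithm and \eqref{bal} give
\[
\cQ(g)\le\sum_e\cQ(g_e)\le C\mu(g)\log\Big(e+\frac{Cne^{h^{3/4}}}{\mu(g)}\Big).
\]
Since $a\ge h$, it follows that $\mu(g)\le Ce^{-ch}$. Together with \eqref{two}, this proves \eqref{tail}.

We deduce that, for each $N$ and all $h\ge h_N$,
\begin{equation}\label{Phi}
\Phi(2h)\le h^{-N}+\cE .
\end{equation}
Otherwise, \eqref{tail} shows that $\Psi(a)=\int_a^{+\infty}\Phi$ satisfies $\Psi\le-C_Nh^{4/5}\Psi'$ on $[h,2h]$. Then $h^{-N}\le\Psi(2h-1)\le C_Nh\exp(-h^{1/5}/C_N)$, which fails for large $h$.

\subsection*{Step 6. Conclusion}

Let $E$ be $(L,C_0h)$-thin, and let $\|u\|^2+e^{-(C_0h)^{6/5}}\|u\|_*^2\le1$. Then \eqref{norm} holds if $h$ is large. Let $g$ be the restriction of $\rho$ to the part of $E$ where $Q\le2h$ for every $\psi$. By \eqref{E3} and \eqref{E1},
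\[
(C_0h-C)\mu(g)\le C\mu(g)\Big(h+\log\Big(e+\frac2{\mu(g)}\Big)\Big).
\]
If $C_0=C_0(d)$ is large, this gives $\mu(g)\le Ce^{-h}$. With \eqref{Phi}, we obtain
\[
\eps(C_0h)\le C_Nh^{-N}+C\sum_{j\ge h^{3/2}}j\,\eps(j),\qquad h\ge h_N .
\]
Let $N>6$. The number $X=\sup_{h\ge1}h^N\eps(h)$ is finite, and $(C_0h)^N\eps(C_0h)\le C_N+C_Nh^{3-N/2}X$ for $h\ge h_N$. We increase $h_N$ so that the last coefficient is at most $\frac12$. Since $\eps\le1$, this bounds $X$ independently of $L$, and Proposition~\ref{P1} is proved.

\section{Proof of Proposition~\ref{P2}}

Let $\chi=\un_E$. We say that a family $F$ is \emph{null} if $\int_E|F|^2d\mu\to0$. In this section, constants may also depend on the modulus of tameness.

\subsection*{Step 1. Properties of tame families}

Let $m$ be a multiplier with values in an $L^2$ space, with $|m|\le1$ and Lipschitz constant $o(L)$. If $F$ is tame, then $m(D)F$ is tame with the same modulus. Indeed, replacing $m(D)\sum f_\theta$ by $\sum m(\theta)f_\theta$ creates an error $o(1)(\sum\|f_\theta\|_2^2)^{1/2}$.

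There is a function $\varpi_0$, tending to $0$ at $0$, such that for all waves $v$,
\begin{equation}\label{U0}
\|a\|_{L^2(\mu)}\le\delta,\quad\sup_{p\ge2}p^{-d-1}\|a\|_{L^p(\mu)}\le1\quad\implies\quad\int|av|^2d\mu\le\varpi_0(\delta)\|v\|_*^2 .
\end{equation}
To see this, let $\|v\|_*=1$. By Proposition~\ref{P1} and \eqref{level}, the set $\{e^{2j}<|v|^2\le e^{2j+2}\}$ has $|v|^2d\mu$-measure at most $C_Nj^{-N}$. For $j\geq2$, H\"older's inequality with $|a|^2\in L^j$ bounds its contribution by $C_Nj^{2d+2-N/2}$. These bounds are summable, and the region $|v|\le e^j$ contributes at most $e^{2j}\delta^2$.

By approximation, for tame $F$ and functions $|a_i|\le1$ with $\|a_i\|_{L^1(\mu)}\le\delta$, we obtain
\begin{equation}\label{U}
\limsup\iint|a_i||F_i|^2d\mu\,di\le\varpi(\delta),
\end{equation}
where $\varpi$ tends to $0$ at $0$ and depends only on the modulus of $F$.

The identity \eqref{gabor} has the Gaussian version $\int|e^{-r^2|D-\eta|^2}F|^2r^dd\eta=c\,\Gamma_r^0*|F|^2$, where $\Gamma^0$ is a Gaussian density. For tame $F$, $0<r=o(L)$ and $0\le r'=O(r)$, we have
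\begin{equation}\label{desc}
\int_E\Gamma_r^0*|F|^2d\mu\to0\quad\implies\quad\int_E\Gamma_{r'}*|F|^2d\mu\to0 .
\end{equation}
Indeed, the mass of $|F|^2$ outside $Z=\{\Gamma_r^0*\chi<\eps\}$ tends to $0$. The slices of $E$ have density at most $C_K\eps$ in the balls of radius $Kr$ centered on $Z$. Hence $\|\un_Z\Gamma_{r'}*\chi\|_{L^1(\mu)}$ tends to $0$ with $\eps$, uniformly along the sequence, and \eqref{U} applies.

By \eqref{desc}, Proposition~\ref{P2} follows from the case $j=d$ of the following assertion, which we prove by induction on $0\le j\le d$.

\smallskip
\noindent$(H_j)$ \emph{For every tame null family $F$, every sequence of $j$-dimensional affine subspaces $V\subset\R^d$ and every sequence $0<r=o(L)$,}
\[
\mathcal J=\int_V\int_E|e^{-r^2|D-\eta|^2}F|^2d\mu\ r^jd\eta\to0 .
\]

Since the sequence $V$ is arbitrary, the convergence is then uniform in $V$, and it can be integrated over parallel translates.

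\subsection*{Step 2. Cutting a null family along a subspace}

\begin{lemma}\label{cutnull}
Assume $(H_{j-1})$. Let $F$ be tame and null, let $V'$ have dimension $j-1$, and let $0<r=o(L)$. There is a multiplier $m=(m_i)$, with $|m|=1$ and Lipschitz constant at most $Cr$, such that $m(D)F$ is null, and each $m_i$ is supported either in $\{\dist(\cdot,V')\le2/r\}$ or in a ball disjoint from $V'$.
\end{lemma}

\begin{proof}
Write $\dd=\dist(\cdot,V')$. Let $\alpha$ be a fixed compactly supported Lipschitz function, let $0<\varrho\le r$, and put $G=\alpha(\varrho\,\dd(D))F$. For fixed $K\ge1$, we replace $\alpha(\varrho\,\dd(D))$ by $\alpha(\varrho\,\dd(\eta))$ in the Gaussian formula for $\Gamma^0_{K\varrho}*|G|^2$. The squared $L^2$ norm of the error is $O(K^{-2})$. Integrating $(H_{j-1})$ over the translates of $V'$ at distance $O(1/\varrho)$, we get $\limsup\int_E\Gamma_{K\varrho}^0*|G|^2d\mu\le C_\alpha K^{-2}$. Letting $K\to+\infty$ slowly along the sequence, we deduce from \eqref{desc} that
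\begin{equation}\label{slab}
\int_E\Gamma_{r'}*|\alpha(\varrho\,\dd(D))F|^2d\mu\to0\quad\text{whenever }0\le r'=O(\varrho).
\end{equation}

Fix $\delta>0$. Let $w(k)$ be the time average, with the weight of $\mu$, of the squared modulus of the spatial Fourier coefficient of $\chi$ at $k$. The function
\[
\Upsilon(\varrho)=\sum_kw(k)\int_0^\varrho|\partial_z\widehat\Gamma(4zk)|\,dz
\]
is continuous, nondecreasing and bounded by $C$, and $\|(\Gamma_{4\varrho}-\Gamma_{4\varrho'})*\chi\|_{L^2(\mu)}^2\le2|\Upsilon(\varrho)-\Upsilon(\varrho')|$. Let $r_0=r$. Let $r_i$ be the minimum of $r_{i-1}/2$ and of the least $\varrho\ge0$ with $\Upsilon(r_{i-1})-\Upsilon(\varrho)\le\delta^2$. We reach $r_P=0$ after $P\le1+C\delta^{-2}$ steps. For each $i$,
\begin{equation}\label{alt}
r_i=r_{i-1}/2\qquad\text{or}\qquad\|(\Gamma_{4r_{i-1}}-\Gamma_{4r_i})*\chi\|_{L^2(\mu)}\le2\delta .
\end{equation}

Take smooth $\alpha,\widetilde\alpha\ge0$ with $\alpha^2+\widetilde\alpha^2=1$, $\alpha=1$ on $[0,1]$ and $\alpha=0$ on $[2,+\infty)$. Set $b_0=\alpha(r_0\dd)$ and
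\[
b_i=\alpha(r_i\dd)\,\widetilde\alpha(r_{i-1}\dd)=\alpha(r_i\dd)-(1-\widetilde\alpha)(r_{i-1}\dd),\qquad1\le i\le P,
\]
so that $\sum b_i^2=1$. By \eqref{slab}, and by the nullity of $F$ when $i=P$, we have $\int_E\Gamma_{r'}*|b_i(D)F|^2d\mu\to0$ for $r'=O(r_i)$. Then \eqref{alt} and \eqref{U} give
\[
\limsup\sum_{i=1}^P\int_E\Gamma_{4r_{i-1}}*|b_i(D)F|^2d\mu\le\varpi(2\delta).
\]
Let $m$ have the components $b_0$ and $b_i\phi_{4r_{i-1},\eta}$, for $1\le i\le P$ and $\eta\in\R^d$. Then $|m|=1$, and $m$ is $Cr$-Lipschitz because the $b_i$ have bounded overlap. A nonzero component of the second kind is supported in a ball of radius $1/(4r_{i-1})$ which contains a point where $\dd\ge1/r_{i-1}$. By \eqref{gabor}, $m(D)F$ is null if we let $\delta\to0$ slowly along the sequence.
\end{proof}

\subsection*{Step 3. Outer functions}

We now prove $(H_j)$, assuming $(H_{j-1})$ if $j\ge1$. We use a large constant $M$, then a small constant $\delta$, then a large constant $K$. In this step, $L^p$ norms refer to $L^{-2}dt\,dx$ on $\R\times\T$, so that $\|\chi\|_2\le1$.

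For $\eta\in V$, let $\Pi_\eta$ and $\mathsf P_\eta$ be the space-time multipliers $\un_{\{\tau+2k\cdot\eta\le0\}}$ and $e^{-r^2|\tau+2k\cdot\eta|}$. They are the Riesz projection and the Poisson integral along the rays $t\mapsto(t,x+2t\eta)$. On each ray, $O_\eta=\exp(2M\Pi_\eta\chi)$ is a bounded outer function of the lower half-plane. Thus $O_\eta-1$ is in the range of $\Pi_\eta$, its $L^2$ and $L^\infty$ norms are at most $C_M$, and
\begin{equation}\label{outer}
|O_\eta|=e^{M\chi},\qquad|\mathsf P_\eta O_\eta|=e^{M\mathsf P_\eta\chi}.
\end{equation}

Up to an error $o(1)$ in $\mathcal J$, we may restrict $\eta$ to a large simplex of $V$. We apply Lemma~\ref{cutting} to the hyperplanes $\{\eta\in V:\ \tau+2k\cdot\eta=0\}$, weighted by the spectral measure $|\widehat\chi|^2$. This measure does not charge $\{\tau+2k\cdot\eta=0\}$ for any fixed $\eta$. We obtain at most $C_\delta$ simplices $\sS$ such that $\|(\Pi_\eta-\Pi_{\eta'})\chi\|_2\le\delta$, and hence $\|O_\eta-O_{\eta'}\|_2\le C_M\delta$, for $\eta,\eta'\in\sS$. When $j=0$, we simply take $\sS=V$. If $\eta_0,\dots,\eta_j$ are the vertices of $\sS$, put
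\[
O_\sS=1+\Pi_{\eta_0}\cdots\Pi_{\eta_j}(O_{\eta_0}-1).
\]
We have $\|(1-\Pi_{\eta_i})(O_{\eta_0}-1)\|_2\le C_M\delta$, and $\Pi_\eta$ has norm $O(p)$ on $L^p$ for $p\geq2$. Therefore
\begin{equation}\label{close}
\|O_\sS-O_\eta\|_2\le C_M\delta,\qquad\|O_\sS-O_\eta\|_p\le C_Mp^{d+1},\qquad\eta\in\sS,\ p\ge2 .
\end{equation}
By convexity, $\tau+2k\cdot\eta\le0$ on the spectrum of $O_\sS$, for all $\eta\in\sS$.

We claim that, for every wave $v$,
\begin{equation}\label{jensen}
\int_\sS\int|\mathsf P_\eta O_\sS|^2\,|e^{-r^2|D-\eta|^2}v|^2d\mu\ r^jd\eta\le C\int|O_\sS v|^2d\mu .
\end{equation}
Let $l_\eta(\tau,k)=|\eta|^2-\tau-2k\cdot\eta$. A frequency of $\zeta O_\sS v$ is a sum $(\tau_1,0)+(\tau_2,k_2)+(-|\xi|^2,\xi)$ of frequencies of the three factors. At such a point, for $\eta\in\sS$,
\[
l_\eta=|\tau_1|+|\tau_2+2k_2\cdot\eta|+|\xi-\eta|^2\ge0 .
\]
The multiplier $e^{-r^2l_\eta}$ thus maps $\zeta O_\sS v$ to $\zeta(t-ir^2)(\mathsf P_\eta O_\sS)e^{-r^2|D-\eta|^2}v$, and $|\zeta(t-ir^2)|\ge c|\zeta(t)|$. At a fixed frequency, the function $\eta\mapsto l_\eta$ is nonnegative on the convex set $\sS$ and has Hessian $2I$. Hence $l_\eta\ge|\eta-\eta_*|^2$ on $\sS$, where $\eta_*$ is its minimum point, and $\int_\sS e^{-2r^2l_\eta}r^jd\eta\le C$. Plancherel's theorem gives \eqref{jensen}.

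\subsection*{Step 4. End of the induction}

Let $V'$ run over the affine hulls of the facets of all the simplices. We apply Lemma~\ref{cutnull} to each of them in turn, with $r/K$ in place of $r$. We obtain a null family $G=m(D)F$, with the same modulus as $F$, where $|m|=1$ and $m$ is $C_\delta r/K$-Lipschitz. When $j=0$, we take $G=F$.

Each component of $m$ is supported either within distance $2K/r$ of some $V'$, or in a convex set which avoids all the $V'$. Such a convex set meets at most one simplex. Let $m_\sS$ consist of the components of the second kind whose convex set meets $\sS$, and let $G_\sS=m_\sS(D)F$. The $G_\sS$ are disjoint subfamilies of $G$.

By $(H_{j-1})$, the points $\eta$ within distance $2K/r$ of some $V'$ contribute $o(1)$ to $\mathcal J$. At the other points of $\sS$, we have $|m_\sS(\eta)|=1$. Replacing $m_\sS(\eta)$ by $m_\sS(D)$, we get
\begin{equation}\label{red}
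\mathcal J\le2\sum_\sS\int_\sS\int_E|e^{-r^2|D-\eta|^2}G_\sS|^2d\mu\ r^jd\eta+C_\delta K^{-2}+o(1).
\end{equation}

Choose $G'$ with $\limsup\|G-G'\|\le e^{-M}$ and $\limsup\|G'\|_*\le A(e^{-M})$. Since $G$ is null, \eqref{outer}, \eqref{close} and \eqref{U0} give
\begin{equation}\label{upper}
\limsup\sum_\sS\int|O_\sS G_\sS'|^2d\mu\le2\limsup\int e^{2M\chi}|G'|^2d\mu+C_M\varpi_0(\delta)\le C,
\end{equation}
provided $\delta$ is small in terms of $M$.

For $\eta\in\sS$, let $Z_\eta$ be the part of $E$ where $\mathsf P_\eta\chi<M^{-1/2}$ or $|\mathsf P_\eta(O_\sS-O_\eta)|>1$. The set $E$ has density at most $CM^{-1/2}$ in any ray segment of duration $r^2$ which contains a point of the first kind. By this remark and \eqref{close}, $\mu(Z_\eta)\le CM^{-1/2}$ for small $\delta$. We apply \eqref{U} to the family $(e^{-r^2|D-\eta|^2}G)_{\eta\in V}$, whose modulus depends only on that of $F$. It shows that the sets $Z_\eta$ contribute at most $C\varpi(CM^{-1/2})+o(1)$ to \eqref{red}.

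On $E\setminus Z_\eta$, we have $|\mathsf P_\eta O_\sS|\ge e^{\sqrt M}-1$ by \eqref{outer}. There we replace $G$ by $G'$, and use \eqref{jensen} and \eqref{upper}. Altogether,
\[
\limsup\mathcal J\le Ce^{-\sqrt M}+C\varpi(CM^{-1/2})+C_\delta K^{-2}.
\]
We let $K\to+\infty$ and then $M\to+\infty$. This proves $(H_j)$, and with it Proposition~\ref{P2}.

\section{Proof of Theorem~\ref{loc}}\label{sec5}

In this section, $u=e^{it\Delta}f$ is a solution on $\R^d$, with $\|f\|_2=1$ and spectrum in the closed unit ball. For $L\ge1$, let $\Theta(L,T,h)$ be the supremum of $\frac1{T'}\int_E|u|^2$ over all such $u$, all $T'\ge T$ and all $(L,h)$-thin sets $E\subset[0,T']\times\R^d$. It is nonincreasing in $T$ and $h$. Since $|u|^2\le CP_1|u|^2\le CL^dP_L|u|^2$, we have
\begin{equation}\label{triv}
\Theta(L,T,h)\le CL^de^{-h}.
\end{equation}
By Galilean invariance and scaling, the corresponding supremum for spectra in a ball of radius $1/L_1$ is $\Theta(L/L_1,T/L_1^2,h)$. It follows that
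\begin{equation}\label{sub}
\Theta(L_1L_2,T,2h+C)\le\Theta(L_1,T,h)+C\,\Theta(L_2,T/L_1^2,h).
\end{equation}
Indeed, let $E$ be $(L_1L_2,2h+C)$-thin. In each time slice, let $E'$ be the union of the cubes of a grid of side $L_1$ in which $E$ has density more than $2^{-d}e^{-h}$. Then $E\setminus E'$ is $(L_1,h)$-thin and $E'$ is $(L_1L_2,h)$-thin. Moreover $\un_{E'}\le C\Gamma_{L_1}*\un_{E'}$, so that \eqref{gabor} gives \eqref{sub}.

\subsection*{Step 1. Periodization}

Let $L\ge2$ and $T\ge L^2$. Choose real functions $\varphi_\theta=\varphi(L(\cdot-\theta))$, with $\varphi\in C_c^\infty(B(0,1))$, whose squares sum to $1$ over $\theta\in(dL)^{-1}\Z^d$. Given $t_0\in[-L^2,T]$ and a cube $U=z+[0,L^3)^d$, put
\[
g_\theta=\varphi_\theta(D)u(t_0),\qquad M_\theta=\frac1{|U|}\int_U|g_\theta|^2,\qquad M=\sum_{\theta\in\Lambda}M_\theta .
\]
We choose $(t_0,z)$ at random with the probability law $M\,dt_0\,dz/(T+L^2)$. Let $g_\theta^U$ be the periodic extension of $g_\theta|_U$. Let $v$ be the wave with initial datum $M^{-1/2}\sum_\theta\varphi_\theta(D)g_\theta^U$, so that $\|v\|\le1$.

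For $0\le t\le L^2$, the difference $u(t_0+t)-M^{1/2}v(t)$ is obtained by applying the multiplier $(e^{-it|\xi|^2}\varphi_\theta)_{\theta\in\Lambda}$ to the vector $(g_\theta-g_\theta^U)$, which vanishes on $U$. By \eqref{local} with $y=L^2$, its squared $L^2(U)$ norm is at most
\[
C\sum_\theta\Big(\int_{U^c}|g_\theta|^2P_y\un_U+\int_U|g_\theta|^2P_y\un_{U^c}\Big).
\]
Averaging in $z$, we find
\begin{equation}\label{approx}
\mathbb E\,\frac1{|U|}\int_U|M^{-1/2}u(t_0+t)-v(t)|^2\le C\frac{\log L}L .
\end{equation}
For a function $0\le a\le1$ supported in $[0,T]\times\R^d$, let $a^U$ be the spatially periodic extension of $a(t_0+t,x)\un_{[0,L^2]\times U}(t,x)$. The estimate \eqref{approx} gives
\begin{equation}\label{transfer}
\mathbb E\int_{\R\times\T}a^U|v|^2L^{-2}dt\,dx=\frac1{T+L^2}\int a|u|^2+O(L^{-1/3}).
\end{equation}
On $[0,L^2]\times\T$, the measures $L^{-2}dt\,dx$ and $\mu$ are comparable.

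Given $h$, we split $g_\theta$ according to whether $|g_\theta|^2\le e^hM_\theta$ or not. This yields $v=v'+v''$, with
\begin{equation}\label{trunc}
\|v'\|\le1,\qquad\|v'\|_*^2\le Ce^h,\qquad\mathbb E\|v''\|^2\le\Theta(L^2,T/L^2,h-C).
\end{equation}
For the last bound, let $t_0$ vary and let $U$ run through a fixed grid. The sets $\{|g_\theta|^2>e^hM_\theta\}$ then form an $(L^3,h-C)$-thin set, while $\varphi_\theta(D)u$ has spectrum in a ball of radius $1/L$. We sum over $\theta$ and average over the grids.

\subsection*{Step 2. Uniform integrability}

We claim that
\begin{equation}\label{ui}
\Theta(L,L^{10},h)\le C/h,\qquad L\ge1,\ h\ge1 .
\end{equation}
Let $h$ be large. If $L\le e^{h/2d}$, we use \eqref{triv}. Otherwise $L^{-1/3}\le C/h$. If $E$ is $(L,h)$-thin, then $\un_E^U$ is the indicator of an $(L,h-C)$-thin set. We apply \eqref{transfer}, then \eqref{trunc} with $(h-C)^{6/5}$ in place of $h$, and then Proposition~\ref{P1} to $v'$. This gives the first inequality in
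\[
\Theta(L,L^{10},h)\le\frac Ch+C\,\Theta\big(L^2,L^8,\tfrac12h^{6/5}\big)\le\frac Ch+C\,\Theta\big(L^{1/2},L^5,\tfrac19h^{6/5}\big).
\]
The second one follows by iterating \eqref{sub} twice. Let $X(L)=\sup_{h\ge1}h\,\Theta(L,L^{10},h)$. Since $\Theta\le1$, and $9Ch^{-1/5}\le\frac12$ for large $h$, we get $X(L)\le C+\frac12X(L^{1/2})$. By \eqref{triv}, $X$ is bounded on $[1,4]$. This proves \eqref{ui}.

\subsection*{Step 3. The case $T\ge\ell^{44}$}

Under the assumption of Theorem~\ref{loc}, the identity \eqref{gabor} shows that
\begin{equation}\label{lower}
\frac1T\int_E\Gamma_\ell*|u|^2\ge\gamma
\end{equation}
whenever the spectrum of $f$ lies in $\Sigma$. If the theorem fails for times $T\ge\ell^{44}$, there is thus a sequence along which $\ell\to+\infty$, \eqref{lower} holds and $\frac1T\int_E|u|^2\to0$.

We periodize with $L=\ell^2$, and denote by $E^U$ the set with indicator $\un_E^U$. On $U$, the functions $(\Gamma_\ell*\un_E)^U$ and $\Gamma_\ell*\un_{E^U}$ differ by at most $\Gamma_\ell*\un_{U^c}$. The mean contribution of this difference is $o(1)$, by \eqref{approx}. Therefore \eqref{transfer} gives
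\[
\mathbb E\int_{E^U}|v|^2d\mu\to0,\qquad\liminf\mathbb E\int_{E^U}\Gamma_\ell*|v|^2d\mu\ge c\gamma .
\]
The last integral is at most $1$. It is thus at least $c\gamma/3$ with probability at least $c\gamma/3$, for large $\ell$.

Since $T/L^2\ge(L^2)^{10}$, the estimates \eqref{trunc} and \eqref{ui} give $\mathbb E\|v''\|^2\le C/h$ for all large $h$. By Chebyshev's inequality, there are constants $A_i=A_i(d,\gamma)$ with the following property. Outside an event of probability $c\gamma/6$, the wave $v$ is within distance $2^{-i}$ of $\{\|\cdot\|_*\le A_i\}$ for every $i\ge1$. We can therefore select $(t_0,z)$ along the sequence so that $v$ is tame and
\[
\int_{E^U}|v|^2d\mu\to0,\qquad\int_{E^U}\Gamma_\ell*|v|^2d\mu\ge c\gamma/3 .
\]
As $\ell=o(L)$, this contradicts Proposition~\ref{P2}.

\subsection*{Step 4. The case $T\ge\ell^{2+\delta}$}

Let $q\ge44/\delta$ be a fixed integer and $\ell_1=\ell^{1/q}$. For $0\le i<q$, we have $T\ell_1^{-2i}\ge\ell_1^{44}$. We may thus apply Step~3, after a Galilean transformation and a scaling, inside any ball of radius $\ell_1^{-i}$. A lower bound $\gamma_{i+1}$ for the parts of $\Sigma$ in balls of radius $\ell_1^{-i-1}$ then implies a lower bound $\gamma_i=\gamma_i(d,\gamma_{i+1})>0$ for its parts in balls of radius $\ell_1^{-i}$, provided $\ell_1$ is large. Starting from $\gamma_q=\gamma$, we obtain Theorem~\ref{loc} with $c=\gamma_0$.

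\section{Appendix}

\subsection{Two technical lemmas}

The first one is the cutting lemma of discrete geometry \cite{CF}. The form below, with a polynomial bound and a general measure, is obtained by triangulating the arrangement of a $\delta$-net given by the theorem of Haussler and Welzl \cite{HW}.

\begin{lemma}\label{cutting}
Let $\Omega\subset\R^j$ be a $j$-simplex, let $\nu$ be a Borel measure of mass at most $1$ on the set of affine hyperplanes, and let $0<\delta<1$. Then $\Omega$ is the union of at most $C_j\delta^{-C_j}$ closed $j$-simplices with disjoint interiors, such that the hyperplanes which meet the interior of any one of them have measure at most $\delta$.
\end{lemma}

The second one rests on the following consequence of Pinsker's inequality. On an abelian group with Haar measure, let $g^i=p_i*g^{i+1}$ and $f^i=p_i*f^{i+1}$, $0\le i<J$, be nonnegative integrable functions, the $p_i$ being probability densities. Let $|k_i|\le Cp_i$, and write $\mathcal D(g|f)=\int g\log(g/f)$. When these entropies are finite,
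\begin{equation}\label{chain}
\sum_{i<J}\int g^i\Big|\frac{k_i*g^{i+1}}{g^i}-\frac{k_i*f^{i+1}}{f^i}\Big|^2\le C'\big(\mathcal D(g^J|f^J)-\mathcal D(g^0|f^0)\big).
\end{equation}
Indeed, at a point $z$, the two quotients are the means of the bounded function $(k_i/p_i)(z-\cdot)$ for the probability densities $p_i(z-\cdot)g^{i+1}/g^i(z)$ and $p_i(z-\cdot)f^{i+1}/f^i(z)$. By Pinsker's inequality, their squared difference is controlled by the relative entropy of these densities. The integral of this entropy against $g^i(z)\,dz$ is $\mathcal D(g^{i+1}|f^{i+1})-\mathcal D(g^i|f^i)$, and the sum telescopes. When $g^J\le f^J$, Jensen's inequality bounds the right-hand side of \eqref{chain} by
\begin{equation}\label{chain2}
C'\Big(\int g^0\Big)\log\frac{\int f^0}{\int g^0}.
\end{equation}

\begin{lemma}\label{entropy}
The estimates \eqref{E1}, \eqref{E2} and \eqref{E3} hold.
\end{lemma}

\begin{proof}
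We have $g_y=P_{y/2}g_{y/2}$ and $K_yg=\psi(yD)e^{y|D|/2}g_{y/2}$, where the last operator has a kernel bounded by $C$ times that of $P_{y/2}$. Thus \eqref{chain} applies in each time slice, and we integrate it in time. For \eqref{E1}, we compare both $g$ and $f$ with $f+g$ by \eqref{chain2}, and use $\mu(f)\log(1+\mu(g)/\mu(f))\le\mu(g)$. For \eqref{E2}, we take $f=1$ in \eqref{chain} and use Jensen's inequality.

Assume now that $g$ vanishes outside an $(L,h)$-thin set $E$, and let $H(z)=\int g_z\log g_z\,d\mu$ for $z\ge0$. We have $P_L\log g_L\le\log g_L+C$ by Harnack's inequality, and $P_L\un_E\le Ce^{-h}$. By Jensen's inequality,
\[
H(0)-H(L)\ge\int g\log\frac g{g_L}d\mu-C\mu(g)\ge\mu(g)\log\frac{\mu(g)}{\mu(\un_Eg_L)}-C\mu(g)\ge(h-C)\mu(g).
\]
Since $g_z$ is harmonic in $(x,z)$, we have $H''(z)=\int|\nabla_{x,z}g_z|^2/g_z\,d\mu\le Cz^{-2}\mu(g)$, and $H'(+\infty)=0$. Hence
\[
H(0)-H(L)\le\int_0^LzH''(z)\,dz+C\mu(g).
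\]
We write $z\nabla_{x,z}g_z=\sum_\psi\sum_{y\in2^\Z L}A_{z,y}K_yg$, where the kernel of $A_{z,y}$ is bounded by that of $P_y$ times $C\min(z/y,(y/z)^{d+1})$. Moreover $g_{2y}\le C\max(y/z,(z/y)^d)g_z$. By the Cauchy--Schwarz inequality,
\[
\int\frac{|A_{z,y}K_yg|^2}{g_z}d\mu\le C\min\Big(\frac zy,\frac yz\Big)\int\frac{|K_yg|^2}{g_y}d\mu,
\]
and therefore
\[
z^2H''(z)\le C\sum_\psi\sum_{y\in2^\Z L}\min\Big(\frac zy,\frac yz\Big)^{1/2}\int\frac{|K_yg|^2}{g_y}d\mu .
\]
We integrate against $dz/z$ on $(0,L)$. The scales $y>L$ contribute at most $C\mu(g)$, and \eqref{E3} follows.
\end{proof}

\subsection{Spectral inequalities and controllability in any time}

Results of the following type, with explicit costs, can be found in \cite{SSY,GK}. We give a short proof of the qualitative form used above.

\begin{proposition}\label{anytime}
Let $\omega$ be thick. Assume that there is $K>0$ such that, for every $b>0$, the estimate \eqref{spec} holds for all $\lambda\ge\lambda_0(b)$. Then \eqref{obs} holds for every $T>0$.
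\end{proposition}

\begin{proof}
Let $A=(-\Delta)^s$, and suppose that $\|f_n\|_2=1$ and $\int_0^T\|e^{itA}f_n\|_{L^2(\omega)}^2dt\to0$. The functions $\log\|e^{izA}f_n\|_{L^2(\omega)}$ are subharmonic and nonpositive in the upper half-plane. By the Poisson inequality, they tend to $-\infty$ at each point. The Stone--Weierstrass theorem then gives $\|\varphi(A)f_n\|_{L^2(\omega)}\to0$ for all $\varphi\in C_c([0,+\infty))$. By Theorem~\ref{LS}, $\|\varphi(A)f_n\|_2\to0$.

Let $0\ne\chi\in C_c^\infty(0,T)$. By Plancherel's theorem, $\int\|\widehat\chi(\lambda-A)f_n\|^2_{L^2(\omega)}d\lambda\to0$. Write $\widehat\chi=\chi_1+\chi_2$, with $\chi_1=\widehat\chi\un_{[-b,b]}$. We apply \eqref{spec} to $\chi_1(\lambda-A)f_n$ for $\lambda\ge\lambda_0(b)$; the other values of $\lambda$ are negligible by the first part of the proof. In the limit, $\|\chi_1\|_{L^2(\R)}\le K\|\chi_2\|_{L^2(\R)}$, which is false when $b$ is large.
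\end{proof}

\end{document}
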